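\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\av}[1]{\big[\!\big[#1\big]\!\big]}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{Div}

\begin{document}

\title[Steady states with diffuse walls of arbitrary temperature]{Steady states of the Boltzmann equation in a cylinder with diffuse walls of arbitrary temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

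\begin{abstract}
We study the stationary Boltzmann equation in an infinite cylinder over a bounded $C^2$ planar domain, with purely diffuse reflection at the wall. No restriction is placed on the size of the wall temperature variation, the tangential wall velocity, or the Knudsen number. For cutoff kernels that grow at most like hard spheres and whose cross section vanishes to third order at zero relative speed, we construct a positive bounded solution with any prescribed energy or wall flux. If the cross section also vanishes near zero and decays fast enough at infinity, the mass can be prescribed instead. The main step is a bound on the Riesz potential of the particle flux, which prevents the collisions from concentrating in the gas or at the wall.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\textit{The stationary Boltzmann equation} describes a rarefied gas that is kept out of equilibrium by its surroundings. The basic example is a gas in a closed vessel whose wall is unevenly heated or slides along itself. No particle leaves the vessel, but heat and momentum pass through the gas, and the steady state is in general not a Maxwellian. The first question is whether such a state exists when the forcing is strong and the gas is neither very dilute nor very dense.

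We consider this question for flows in a cylinder $\Omega\times\R$ that do not depend on the axial coordinate:
\begin{equation}\label{BE}
\xi\cdot\nabla_xF=Q(F,F),\qquad x\in\Omega\subset\R^2,\quad v=(\xi,\zeta)\in\R^2\times\R .
\end{equation}
Here $\Omega$ is a bounded connected open set with $C^2$ boundary and outward normal $n$. It need not be convex or simply connected. The collision operator is
\[
Q(F,F)=\int_{\R^3\times\S^2}B\,(F'F'_*-FF_*)\,d\sigma dv_*=Q_+(F,F)-\nu[F]F,
\]
where $F_*$, $F'$, $F'_*$ are the values of $F(x,\cdot)$ at $v_*$ and at
\[
v'=\frac{v+v_*}{2}+\frac{|u|}{2}\sigma,\qquad v'_*=\frac{v+v_*}{2}-\frac{|u|}{2}\sigma,\qquad u:=v-v_* .
\]
We write the kernel in terms of the total cross section $\Sigma$, which absorbs the Knudsen number:
\[
B=|u|\,\Sigma(|u|)\,b\Big(|u|,\frac{u}{|u|}\cdot\sigma\Big),\qquad \int_{\S^2}b\,d\sigma=1 .
\]
We assume that, for some constant $A\ge15$,
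\begin{equation}\label{H1}
0\le b\le A,\qquad 0\le\Sigma(r)\le A\min\{1,r^3\},\qquad \Sigma(r)\ge A^{-1}r^{-A}\ \text{ for } r\ge A .
\end{equation}
This covers $\Sigma=r^{\gamma-1}\one_{r\ge\eta}$ for all $\gamma\le1$ and $\eta>0$, that is, hard spheres and hard and soft potentials cut off at small relative speeds. It also covers untruncated cross sections such as $r^4/(1+r^4)$, which vanishes at the rate given by the threshold law for $p$-wave scattering \cite{Wigner}. To prescribe the mass we shall assume in addition that
\begin{equation}\label{H2}
\Sigma(r)=0\ \text{ for } r\le A^{-1},\qquad \Sigma(r)\le Ar^{-15}\ \text{ for } r\geq 1.
\end{equation}
A kernel satisfying \eqref{H1} and \eqref{H2} can agree with the hard-sphere kernel on any given compact interval of positive relative speeds.

Let $\gamma_\pm=\{(x,v)\in\p\Omega\times\R^3:\pm\xi\cdot n(x)>0\}$ and $d\gamma=|\xi\cdot n|\,dSdv$. The diffuse boundary condition is
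\begin{equation}\label{BC}
F(x,v)=M(x,v)\,z_F(x)\ \text{ on }\gamma_-,\qquad z_F(x):=\int_{\xi\cdot n>0}F\,\xi\cdot n\,dv .
\end{equation}
We only ask that $M$ be measurable and satisfy
\begin{equation}\label{HM}
\int_{\xi\cdot n<0}M\,|\xi\cdot n|\,dv=1,\qquad A^{-1}e^{-A|v|^2}\le M\le Ae^{-|v|^2/A}.
\end{equation}
For large $A$, this includes the wall Maxwellian $(2\pi\theta_w^2)^{-1}\exp(-|v-u_w|^2/2\theta_w)$ with any measurable temperature $\theta_w(x)$ bounded above and away from zero, and any bounded measurable tangential velocity $u_w(x)$. One expects a one-parameter family of solutions of \eqref{BE}, \eqref{BC}. The natural parameters are the mass, the energy (equivalently, the mean pressure), and the wall flux:
\[
\cM(F):=\iint F\,dvdx,\qquad \cE(F):=\iint|v|^2F\,dvdx,\qquad Z(F):=\int_{\p\Omega}z_F\,dS .
\]

Close to equilibrium the problem is well understood. Guiraud \cite{Guiraud} solved it in convex domains. Esposito, Guo, Kim and Marra \cite{EGKM} constructed stable steady states in general domains when the wall temperature is nearly constant, and they treated the hydrodynamic limit in \cite{EGKM2}. Soft potentials were considered by Duan, Huang, Wang and Zhang \cite{DHWZ}, and Maxwell boundary conditions by Medina \cite{Medina}. All these results need a small temperature variation. We refer to \cite{EM} for a survey.

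Far from equilibrium, the theory is mainly due to Arkeryd and Nouri. They obtained $L^1$ solutions with diffuse reflection in a slab \cite{AN00}. For given incoming data, they obtained $L^1$ solutions between coaxial cylinders \cite{AN05}, in $\R^n$ with a truncation at small velocities \cite{AN02}, and in the plane with truncations at small and at nearly parallel velocities \cite{AN25}. The large-data steady problem in a general domain is pointed out as open in \cite{DHWZ}. For purely diffuse walls far from equilibrium, we know of no result that reaches every mass, or every energy, outside one-dimensional geometries.

Large bounded solutions are known for the time-dependent equation in one space variable. There the interaction functional of Bony \cite{Bony} and Cercignani \cite{Cer} controls the collisions between particles whose paths cross. Biryuk, Craig and Panferov \cite{BCP} combined it with an angular averaging property of the gain term, for bounded kernels cut off at small relative speeds. Zhu \cite{Zhu} recently treated hard spheres, using the entropy dissipation to count the remaining collisions. Serre's compensated integrability \cite{Serre18,Serre19} extends estimates of Bony's type to general divergence-free positive tensors.

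In this paper, we solve the problem \eqref{BE}, \eqref{BC} for wall data of any size, and the solutions that we obtain are bounded.

\subsection{Main results and scheme of the proof}
Let $t_b(x,\xi)=\sup\{t>0: x-s\xi\in\Omega\text{ for }0<s<t\}$ and $x_b=x-t_b\xi$. Given nonnegative functions $G(x,v)$, $\nu(x,v)$ and $z(x)$, the solution of $\xi\cdot\nabla_xF+\nu F=G$ with $F=Mz$ on $\gamma_-$ is
\begin{equation}\label{duh}
\cS(G,\nu,z)(x,v):=e^{-\int_0^{t_b}\nu(x-\tau\xi,v)d\tau}M(x_b,v)z(x_b)+\int_0^{t_b}e^{-\int_0^s\nu(x-\tau\xi,v)d\tau}G(x-s\xi,v)\,ds .
\end{equation}
It is defined a.e.\ in $\Omega\times\R^3$ and a.e.\ on $\gamma_+$. We call $F\ge0$ a \emph{bounded solution} if $F=\cS(Q_+(F,F),\nu[F],z_F)$ and $\jp v^qF$ is essentially bounded on $\Omega\times\R^3$ and on $\gamma_+$ for every $q$.

\begin{theorem}\label{main}
Assume \eqref{H1} and \eqref{HM}. Let $\cF$ be the energy $\cE$ or the wall flux $Z$. If \eqref{H2} holds, $\cF$ may also be the mass $\cM$. Then, for every $m>0$, the problem \eqref{BE}, \eqref{BC} has a bounded solution with $\cF(F)=m$.

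Moreover, every bounded solution with $\cF(F)=m$ is positive a.e.\ and satisfies
\[
C^{-1}\le z_F\le C,\qquad F+Q_+(F,F)+\nu[F]F\le C_q\jp v^{-q}\quad\text{for all }q\ge0,
\]
where the constants depend only on $\Omega$, $A$, $m$ and $q$.
\end{theorem}

In particular, \eqref{BE} holds in the sense of distributions without renormalization, and mass, momentum and energy are locally conserved. We do not prove uniqueness or stability. The pure hard-sphere kernel $\Sigma\equiv1$ is not covered, and without \eqref{H2} we do not know whether every mass is attained.

We now describe the proof. The wall flux, the entropy dissipation and the number of collisions are all invariant under the scaling $F\mapsto\lambda F(\lambda x,v)$, so the problem is critical. Also, the incoming data are unknown and controlled only in $L^1$: the term $z_F\log z_F$ cancels in the entropy balance. We must therefore exclude concentration without help from the data.

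We first bound the total number of collisions by compensated integrability and the entropy dissipation. The key step is then the estimate (Lemma \ref{riesz})
\begin{equation}\label{key}
\sup_{x_0\in\R^2}\iint\frac{|\xi|\,F(x,v)}{|x-x_0|}\,dvdx\lesssim Z+Z^2 .
\end{equation}
A single free flight can contribute arbitrarily much to this integral while it moves away from $x_0$. Its contribution while it approaches $x_0$ is bounded on average, because the gain term and the wall both spread particles in angle. Since the vessel is closed, conservation of mass makes the total inward and outward contributions equal, and \eqref{key} follows. Hence the particle flux is small at some controlled scale around every point. The momentum balance then shows that few collisions occur near that point, which gives bounds for all moments. A pointwise estimate on the gain term turns these into a bound for $F$. To prescribe the mass, we show that a large wall flux cannot be sustained by a small amount of very hot gas (Lemma \ref{massflux}). Finally, we apply Schauder's theorem to a map whose fixed points satisfy the exact conservation laws and $H$-theorem.

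\medskip
\noindent\textbf{Notations.} We write $\jp v=(1+|v|^2)^{1/2}$ and $\av{h}=\int_{\S^2}h\,b\,d\sigma$. The planar parts of $v_*,v',v'_*$ are $\xi_*,\xi',\xi'_*$, and $\R^2$ is identified with $\R^2\times\{0\}$. The quantities $|u|$,
\[
R:=\tfrac12|\xi+\xi_*|+|u|\qquad\text{and}\qquad E:=(|v|^2+|v_*|^2)^{1/2}
\]
are unchanged by a collision, and
\begin{equation}\label{Rfacts}
|\xi|,\ |\xi_*|,\ |\xi'|,\ |\xi'_*|\ \le R\le\min\{|\xi|,|\xi_*|\}+2|u| .
\end{equation}
We shall also use the modified kernels $\chi B$, where
\[
\chi=\lambda e^{-\varepsilon E^2},\qquad 0<\lambda\le1,\quad 0\le\varepsilon\le1 .
\]
The corresponding operators are $Q^\chi$, $Q^\chi_+$, $\nu^\chi$, and a \emph{$\chi$-solution} is a bounded solution for the kernel $\chi B$. We set
\[
\rho=\int F\,dv,\qquad j=\int|\xi|F\,dv,\qquad T=\int\xi\otimes\xi\,F\,dv,\qquad m_q=\int\jp v^qF\,dv,
\]
\[
d\cN=\chi|u|\Sigma\,FF_*\,dvdv_*dx,\qquad g_\Psi(x)=\iint\chi\Sigma\,\Psi\,FF_*\,dvdv_*,\qquad Ih(x)=\int_\Omega\frac{h(y)}{|x-y|}\,dy,
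\]
where $\Psi$ is a function of $(v,v_*)$. For $U\subset\R^2$, $\cN(U)$ is the measure of $\{x\in U\cap\Omega\}$. For a function $\psi$ of velocity, possibly depending on $x$, we put
\[
\Delta\psi:=\av{\psi(v')+\psi(v'_*)}-\psi(v)-\psi(v_*).
\]
Unless stated otherwise, $c$, $C$ and the constants in $\lesssim$ depend only on $\Omega$, $A$ and the weight exponents involved. They never depend on $\chi$.

\section{Preliminaries}

\subsection{Averages over the collision sphere}
The first lemma measures how a collision spreads the planar velocity. Estimate \eqref{s2} is a stationary counterpart of the angular averaging in \cite{BCP}.

\begin{lemma}\label{sphere}
Let $u\ne0$, $e\in\S^1$, $t>0$, and let $H\ge0$ be a Borel function on $\S^1$. Then
\begin{gather}
\av{\one_{|\xi'\cdot e|\le t}}+\av{\one_{|\xi'_*\cdot e|\le t}}\lesssim t/|u|,\label{s1}\\
\av{|\xi'|^{-1}H(\xi'/|\xi'|)}\lesssim|u|^{-1}\int_{\S^1}H\,d\omega,\label{s2}\\
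\av{\log(|\xi'|/|\xi'\cdot e|)}\lesssim\log(2R/|u|),\qquad \av{|\xi'|^{-5/4}}\lesssim|u|^{-5/4}.\label{s3}
\end{gather}
Furthermore, there is $c>0$ such that
\begin{equation}\label{s4}
\av{\one_{|\xi'\cdot e||\xi'_*|\ge c|u|R}}\ge1/2 .
\end{equation}
\end{lemma}
\begin{proof}
Under $d\sigma/4\pi$, the variable $\sigma\cdot e$ is uniform on $[-1,1]$. Since $b\le A$, this gives \eqref{s1}. If $H$ is continuous and $\xi'\neq0$, then
\[
|\xi'|^{-1}H(\xi'/|\xi'|)\le\liminf_{t\to0}\frac1{2t}\int_{\S^1}H(\omega)\one_{|\xi'\cdot\omega^\perp|\le t}\,d\omega ,
\]
so \eqref{s2} follows from Fatou's lemma and \eqref{s1}. It is an inequality between measures on $\S^1$, and hence extends to Borel $H$.

The first bound in \eqref{s3} follows from \eqref{s1} and $|\xi'|\le R$. For the second, the projection of $d\sigma$ onto the plane has density $2(1-|y|^2)^{-1/2}$ on the unit disc. In polar coordinates one sees that any disc of radius $t$ has mass $O(t^{3/2})$. Thus $\av{\one_{|\xi'|\le t|u|}}\lesssim t^{3/2}$, which suffices because $5/4<3/2$.

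By \eqref{s1}, for small $c$ we have $|\xi'\cdot e|\ge c|u|$ and $|\xi'_*|\ge c|u|$ on a set of $b\,d\sigma$-measure at least $1/2$. This proves \eqref{s4} if $R\le2|u|$. If $R>2|u|$, we use instead that $|\xi'_*|\ge R-\frac32|u|\ge R/4$.
\end{proof}

Inequality \eqref{p2} below is a form of Povzner's lemma \cite{Povzner}. Inequality \eqref{p1} has the opposite sign and involves only the planar speed.

\begin{lemma}\label{povzner}
There are $k\in(1,2)$ and $c\in(0,1)$ such that
\begin{equation}\label{p1}
\Delta|\xi|^k\ge cR^k-3R^k\one_{\min\{|\xi|,|\xi_*|\}\ge cR}.
\end{equation}
For every $q\ge4$ there is $c\in(0,1/8)$ such that
\begin{equation}\label{p2}
\Delta|v|^q\le-cE^q+2E^q\one_{\min\{|v|,|v_*|\}\ge cE}.
\end{equation}
\end{lemma}
\begin{proof}
We use only that $b$ is a probability density bounded by $A$. This implies $\av{(\sigma\cdot e)^2}\gtrsim1$ and $\av{1-(\sigma\cdot e)^2}\gtrsim1$ for all $e\in\S^2$. By homogeneity, we may take $R=1$ in \eqref{p1} and $E=1$ in \eqref{p2}. Since $\Delta|\xi|^k\ge-2$ and $\Delta|v|^q\le1$, only the cases where the minimum is small need proof.

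Let $s=\min\{|\xi|,|\xi_*|\}\le1/4$, so that $|u|\ge3/8$ by \eqref{Rfacts}. Take $e\in\S^1$ orthogonal to $\xi+\xi_*$. Reflecting $\xi'_*$ across the line $e^\perp$ and using the triangle inequality, we get
\[
|\xi'|+|\xi'_*|\ge\big(|\xi+\xi_*|^2+|u|^2(\sigma\cdot e)^2\big)^{1/2}\ge|\xi+\xi_*|+c(\sigma\cdot e)^2 .
\]
Also $|\xi|+|\xi_*|\le|\xi+\xi_*|+2s$. Hence $\Delta|\xi|\ge c_1-2s$ for some $c_1>0$. Since $t^k\to t$ uniformly on $[0,1]$ as $k\to1$, \eqref{p1} follows.

If $v_*=0$ and $|v|=1$, then $|v'|^q+|v'_*|^q\le|v'|^4+|v'_*|^4=1-\frac12(1-(\sigma\cdot v)^2)$. The function $|v'|^q+|v'_*|^q-|v|^q-|v_*|^q$ is uniformly continuous on $\{E=1\}\times\S^2$. Therefore $\Delta|v|^q\le-c$ when $|v_*|$ is small, and by symmetry when $|v|$ is small.
\end{proof}
The exponent $k$ is fixed from now on.

\subsection{Transport estimates}
We use the standard formula (see \cite{CIP})
\begin{equation}\label{chord}
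\iint h\,dvdx=\int_{\gamma_\pm}\int_0^{t_b(x,\pm\xi)}h(x\mp s\xi,v)\,ds\,d\gamma .
\end{equation}
We also use that, for fixed $x$, the substitution $y=x_b(x,\omega)$, $\omega\in\S^1$, gives
\begin{equation}\label{angle}
d\omega=\frac{|\omega\cdot n(y)|}{|x-y|}\,dS_y\le\frac{dS_y}{|x-y|}
\end{equation}
on the part of $\p\Omega$ visible from $x$. By Sard's theorem, the directions that meet $\p\Omega$ tangentially form a null set.

\begin{lemma}\label{pot}
Let $F=\cS(G,\nu,z)$ with $\nu,z\ge0$ and $0\le G\le Q^\chi_+(F,F)$. Let $0\le\psi(v)\le\jp v^q$, and suppose that $\psi(v')\le\Psi(v,v_*)$ for all $\sigma$. Then
\begin{align}
\int\psi F\,dv&\lesssim\min\Big\{\|z\|_\infty,\int_{\p\Omega}\frac{z(y)}{|x-y|}\,dS_y\Big\}+Ig_\Psi(x)&&\text{a.e.\ in }\Omega,\label{pot1}\\
z_F(x)&\lesssim\|z\|_{L^1}+Ig_R(x)&&\text{a.e.\ on }\p\Omega.\label{pot2}
\end{align}
\end{lemma}
\begin{proof}
Write $F=F_1+F_2$ for the two terms in \eqref{duh}. By \eqref{HM}, $\int\psi F_1\,dv\lesssim\int_{\S^1}z(x_b(x,\omega))\,d\omega$, and \eqref{angle} gives the first term in \eqref{pot1}. For $x\in\p\Omega$ we similarly get
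\begin{equation}\label{wall}
z_{F_1}(x)\lesssim\int_{\p\Omega}\frac{|(x-y)\cdot n(x)|}{|x-y|^2}\,z(y)\,dS_y\lesssim\|z\|_{L^1},
\end{equation}
because $\p\Omega$ is $C^2$.

We treat $F_2$ by duality, using $\int Q^\chi_+(F,F)\phi\,dv=\iint\chi|u|\Sigma\av{\phi(v')}FF_*\,dvdv_*$. Let $\eta\ge0$ vanish outside $\Omega$, and put $H_y(\omega)=\int_0^\infty\eta(y+r\omega)\,dr$. Then $\int_{\S^1}H_y\,d\omega=I\eta(y)$, so \eqref{s2} gives
\[
\iint\eta\psi F_2\,dvdx\le\iint\psi\,G\,|\xi|^{-1}H_y(\xi/|\xi|)\,dvdy\lesssim\int g_\Psi\,I\eta\,dy=\int\eta\,Ig_\Psi\,dx .
\]
Next let $\eta\ge0$ be defined on $\p\Omega$, and put $H_y(\omega)=\eta(x_b(y,-\omega))$. By \eqref{chord}, \eqref{s2}, \eqref{angle} and $|\xi'|\le R$,
\[
\int_{\gamma_+}\eta F_2\,d\gamma\le\iint G\,H_y(\xi/|\xi|)\,dvdy\lesssim\int_{\p\Omega}\eta\,Ig_R\,dS .\qedhere
\]
\end{proof}

\begin{lemma}\label{visible}
Let $\kappa>0$, and let $0\le z\in L^1(\p\Omega)$ satisfy
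\[
z(x)\ge\kappa\int_{\omega\cdot n(x)>0}z(x_b(x,\omega))\,\omega\cdot n(x)\,d\omega\quad\text{a.e.}
\]
Then $z\ge c\|z\|_{L^1}$ a.e., where $c>0$ depends only on $\Omega$ and $\kappa$.
\end{lemma}
\begin{proof}
Say that two distinct boundary points see each other if the open segment between them lies in $\Omega$ and is transversal to $\p\Omega$ at both ends. This condition is open and symmetric, and every point sees some other point. The classes of the equivalence relation that it generates are therefore open, so they are unions of components of $\p\Omega$.

Suppose that there is more than one class. Take a shortest segment from one class to the rest of $\p\Omega$. It is normal to $\p\Omega$ at both ends, and its interior does not meet $\p\Omega$. Since $\Omega$ is connected, each component of $\R^2\setminus\overline\Omega$ is bounded by a single curve, so the interior of the segment lies in $\Omega$. Its ends then see each other, a contradiction.

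By \eqref{angle}, the hypothesis reads $z(x)\ge\kappa\int K(x,y)z(y)\,dS_y$, where $K$ is continuous and positive on the pairs that see each other, and zero elsewhere. The iterated kernels $K^{(i)}$ are lower semicontinuous, and $K^{(i)}(x,y)>0$ if $x$ and $y$ are joined by a chain of $i$ such pairs. Hence $\sum_{i\ge1}(\kappa/2)^iK^{(i)}$ is positive and lower semicontinuous on the compact set $\p\Omega\times\p\Omega$, and so has a positive lower bound. We conclude by summing the inequalities $2^{-i}z\ge(\kappa/2)^iK^{(i)}z$.
\end{proof}

\subsection{Pointwise estimate on the gain term}
Write $Q^\chi_+(F,H)=\iint\chi BF'H'_*\,d\sigma dv_*$. The second part of the next lemma is a form of the compactness of the gain term found by Lions \cite{Lions}.

\begin{lemma}\label{gain}
For $q\ge0$ and $v\in\R^3$,
\begin{equation}\label{gain1}
\jp v^q|Q^\chi_+(F,H)(v)|\lesssim\lambda e^{-\varepsilon|v|^2}\|\jp\cdot^{q+1}F\|_{L^{8/5}}\|\jp\cdot^{q+1}H\|_{L^{8/5}} .
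\end{equation}
If $F_i\rightharpoonup F$ weakly in $L^2(\R^3)$ with supports in a fixed ball, then $Q^\chi_+(F_i,F_i)(v)\to Q^\chi_+(F,F)(v)$ for every $v$.
\end{lemma}
\begin{proof}
We have $\chi\le\lambda e^{-\varepsilon|v|^2}$, $\chi=\lambda e^{-\varepsilon|v'|^2}e^{-\varepsilon|v'_*|^2}$ and $\jp v\le\jp{v'}\jp{v'_*}$. So it is enough to treat $\chi=1$ and $q=0$. Write $v'=v+r\omega$ and $v'_*=v+r'\omega'$, where $\omega,\omega'\in\S^2$ are orthogonal. Then $|u|^2=r^2+r'^2$ and $|u|\,u\cdot\sigma=r'^2-r^2$, so $\Sigma b$ is a bounded function $a(r,r')$. Carleman's representation \cite{Carleman}, in polar coordinates, is
\begin{equation}\label{carl}
Q_+(F,H)(v)=4\int_0^\infty\!\!\int_0^\infty a(r,r')\,\big(\mathcal R[F(v+r\,\cdot)],H(v+r'\,\cdot)\big)_{L^2(\S^2)}\,rr'\,drdr' ,
\end{equation}
where $\mathcal R$ is integration over great circles.

By the Funk--Hecke formula, $\mathcal R$ acts on spherical harmonics of degree $l$ as multiplication by $2\pi P_l(0)=O((1+l)^{-1/2})$, where $P_l$ is the Legendre polynomial. The Sobolev embedding $H^{1/4}(\S^2)\subset L^{8/3}(\S^2)$ and duality give
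\[
|(\mathcal R\phi_1,\phi_2)|\lesssim\|\phi_1\|_{H^{-1/4}}\|\phi_2\|_{H^{-1/4}}\lesssim\|\phi_1\|_{L^{8/5}}\|\phi_2\|_{L^{8/5}} .
\]
Apply this to $\phi_1(\omega)=\int_0^\infty|F(v+r\omega)|\,r\,dr$ and to the analogous function of $H$. By H\"older's inequality,
\[
\phi_1(\omega)\le\Big(\int_0^\infty|\jp\cdot F|^{8/5}(v+r\omega)\,r^2dr\Big)^{5/8}\Big(\int_0^\infty\jp{r+v\cdot\omega}^{-8/3}r^{-2/3}dr\Big)^{3/8}.
\]
The last factor is bounded, which proves \eqref{gain1}.

For the last assertion, fix $v$. The functions $rF_i(v+r\omega)$ converge weakly in $L^2((0,r_0)\times\S^2)$ and vanish for $r>r_0$, for some $r_0$. On this space, the form \eqref{carl} is given by the tensor product of a Hilbert--Schmidt operator and $\mathcal R$. Both are compact, so the tensor product is compact.
\end{proof}

\subsection{Balance laws and entropy dissipation}
We need the planar case of compensated integrability.

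\begin{theorem}[\cite{Serre18,Serre19}; see {\cite[Theorem 1.1]{Serre23}}]\label{CI}
Let $P\in L^1(\R^2)$ take values in the symmetric positive semidefinite $2\times2$ matrices. If its row-wise divergence is a finite measure, then $\int\det P\,dx\le C\,\big(|\Div P|(\R^2)\big)^2$.
\end{theorem}

Let $F$ be a $\chi$-solution. Let $\psi(x,v)$ be Lipschitz in $x$, with $\psi$ and $\nabla_x\psi$ polynomially bounded in $v$. Then \eqref{chord} gives Green's formula
\begin{equation}\label{green}
\iint F\,\xi\cdot\nabla_x\psi\,dvdx+\frac12\int\Delta\psi\,d\cN=\int_{\gamma_+}\psi F\,d\gamma-\int_{\gamma_-}\psi F\,d\gamma .
\end{equation}
For a Lipschitz vector field $X$, the choice $\psi=X\cdot\xi$ gives
\begin{equation}\label{mom}
\int_\Omega\nabla X:T\,dx=\int_{\p\Omega}X\cdot Tn\,dS,\qquad Tn:=\int\xi\,(\xi\cdot n)F\,dv .
\end{equation}
By \eqref{BC} and \eqref{HM}, $n\cdot Tn\gtrsim z_F$. We fix a bounded Lipschitz extension $\tilde n$ of $n$ to $\R^2$.

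\begin{lemma}\label{balance}
Let $F$ be a $\chi$-solution with wall flux $Z$. Then
\begin{gather}
\int_{\gamma_+\cup\gamma_-}\jp v^2F\,d\gamma\lesssim Z,\qquad Z\lesssim\int_\Omega\tr T\,dx\lesssim Z,\label{b1}\\
D:=\int\chi B\,(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}\,d\sigma dvdv_*dx\lesssim Z .\label{b2}
\end{gather}
For every Lipschitz function $\phi\ge0$,
\begin{equation}\label{b3}
\int_\Omega\phi^2\det T\,dx\lesssim\Big(\int_\Omega|\nabla\phi|\tr T\,dx\Big)^2+Z\int_{\p\Omega}\phi^2z_F\,dS .
\end{equation}
\end{lemma}
\begin{proof}
The bound on $\gamma_-$ follows from \eqref{HM}, and the bound on $\gamma_+$ from \eqref{green} with $\psi=\jp v^2$. Taking $X=x$ and $X=\tilde n$ in \eqref{mom} gives the rest of \eqref{b1}.

By \eqref{mom}, $\Div(\phi T\one_\Omega)=T\nabla\phi\,\one_\Omega-\phi\,Tn\,dS$. The Cauchy--Schwarz inequality and \eqref{b1} give $(\int\phi|Tn|\,dS)^2\lesssim Z\int\phi^2z_F\,dS$. So \eqref{b3} follows from Theorem \ref{CI}.

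Let $\mu=c\,e^{-|v|^2}$ be normalized by $\int_{\xi\cdot n>0}\mu\,\xi\cdot n\,dv=1$, and let $F_\delta=F+\delta\mu$. Integration along characteristics gives
\[
\iint Q^\chi(F,F)\log F_\delta\,dvdx=\int_{\gamma_+}F_\delta\log F_\delta\,d\gamma-\int_{\gamma_-}F_\delta\log F_\delta\,d\gamma .
\]
As $\delta\downarrow0$, the boundary terms and the loss term converge by dominated convergence, and the gain term by monotone convergence. Thus $Q^\chi_+(F,F)\log F$ is integrable, and the usual symmetrization gives
\[
\frac D4=\int_{\gamma_-}F\log F\,d\gamma-\int_{\gamma_+}F\log F\,d\gamma .
\]
The first integral is at most $\int z_F\log z_F\,dS+CZ$. As in \cite{DG}, Jensen's inequality gives $\int_{\gamma_+}F\log(F/\mu)\,d\gamma\ge\int z_F\log z_F\,dS$. Together with \eqref{b1}, this proves \eqref{b2}.
\end{proof}

\section{A priori estimate}

Except in Lemma \ref{linf}, $F$ denotes a $\chi$-solution throughout this section, and $Z=Z(F)$. In particular, every quantity that we absorb is finite.

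\subsection{Collisions and particle flux}
The constants in this subsection do not depend on $Z$. The determinant of $T$ only sees pairs of particles with transversal planar velocities. As in the one-dimensional argument of \cite{Zhu}, the entropy dissipation accounts for the other pairs.

\begin{lemma}\label{count}
Let $U\subset\Omega$ be a Borel set, and let $W\ge0$ and $K\ge2$ be functions of $(|u|,R)$. Then
\begin{equation}\label{c1}
\int_{x\in U}W\,d\cN\lesssim\sup\frac{WK\Sigma}{|u|R^2}\int_U\det T\,dx+Z\sup\frac{W}{\log K}.
\end{equation}
In particular, for every constant $K\geq2$,
\begin{equation}\label{c2}
\cN(U)\lesssim K\int_U\det T\,dx+\frac{Z}{\log K},\qquad \int\log\frac{2R}{|u|}\,d\cN\lesssim Z+Z^2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $e(x)$ be a measurable unit eigenvector for the smaller eigenvalue of $T(x)$. Then
\begin{equation}\label{c3}
\iint(\xi\cdot e)^2|\xi_*|^2FF_*\,dvdv_*=(e\cdot Te)\tr T\le2\det T .
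\end{equation}
By \eqref{s4}, the left side of \eqref{c1} is at most
\[
2\int_{x\in U}W\chi B\,\one_{|\xi'\cdot e||\xi'_*|\ge c|u|R}\,FF_*\,d\sigma dvdv_*dx .
\]
We insert the elementary inequality (see \cite{DL})
\[
FF_*\le KF'F'_*+\frac1{\log K}(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}.
\]
The second term is handled by \eqref{b2}. In the first, we bound the indicator by $(\xi'\cdot e)^2|\xi'_*|^2/(c|u|R)^2$, exchange primed and unprimed variables, and use \eqref{c3}. This proves \eqref{c1}.

By \eqref{H1}, $\Sigma/(|u|R^2)\lesssim|u|^2/R^2\le1$, and by \eqref{b3}, $\int_\Omega\det T\,dx\lesssim Z^2$. The first bound in \eqref{c2} is the case $W=1$. The second is the case $K=2R/|u|$, $W=\log K$.
\end{proof}

Let $d\beta=Q^\chi_+(F,F)\,dvdy+F\,d\gamma|_{\gamma_-}$. This measure records the starting points of the free flights. Dropping the exponentials in \eqref{duh} and using \eqref{chord}, we find, for $h\ge0$ on $\R^2\times\R^3$,
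\begin{equation}\label{birth}
\iint hF\,dvdx\le\int\Big(\int_0^\infty h(y+s\xi,v)\,ds\Big)d\beta(y,v).
\end{equation}

\begin{lemma}\label{riesz}
We have $Ij(x_0)\lesssim Z+Z^2$ for every $x_0\in\R^2$.
\end{lemma}
\begin{proof}
Let $\phi=\log|x-x_0|$. Use \eqref{green} with $\psi=\frac12\log(|x-x_0|^2+\delta)$. The collision term vanishes, and the boundary terms cancel by \eqref{BC}. Since $j$ is bounded, we may let $\delta\to0$ and obtain $\iint F\,\xi\cdot\nabla\phi\,dvdx=0$. Hence
\[
Ij(x_0)=\iint F|\xi||\nabla\phi|\,dvdx\le\iint F\,\big(2(\xi\cdot\nabla\phi)_-+|\xi\cdot\nabla^\perp\phi|\big)\,dvdx .
\]
Consider a half-line $y+s\xi$ whose supporting line misses $x_0$, as is the case for $\beta$-a.e.\ $(y,v)$. The integral of $|\xi\cdot\nabla^\perp\phi|$ along it is the angle that it subtends at $x_0$, which is at most $\pi$. The integral of $(\xi\cdot\nabla\phi)_-$ is the total decrease of $\phi$. If $e_y\in\S^1$ is orthogonal to $y-x_0$, the distance from $x_0$ to the line is $|y-x_0||\xi\cdot e_y|/|\xi|$. So this decrease is at most $\log(|\xi|/|\xi\cdot e_y|)$. By \eqref{birth}, \eqref{HM} and \eqref{s3},
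\[
Ij(x_0)\le\int\Big(\pi+2\log\frac{|\xi|}{|\xi\cdot e_y|}\Big)d\beta\lesssim Z+\int\log\frac{2R}{|u|}\,d\cN .
\]
The lemma now follows from \eqref{c2}.
\end{proof}

Multiplying \eqref{pot1} by $j$ and integrating, we obtain, for $\psi$ and $\Psi$ as in Lemma \ref{pot},
\begin{equation}\label{dual}
\int_\Omega j\Big(\int\psi F\,dv\Big)dx\lesssim(Z+Z^2)\Big(Z+\int_\Omega g_\Psi\,dx\Big).
\end{equation}

\subsection{Moment estimate}
In this subsection we assume $Z\le Z_+$, and the constants may depend on $Z_+$. Thus $\cN(\Omega)\lesssim1$ by \eqref{c2}.

\begin{lemma}\label{weighted}
There is a constant $L\ge1$ such that, with $\Psi_L=R^{k+1}\one_{R\ge4L}$,
\[
\int R^k\,d\cN+\int|\xi|^k\,d\beta+\int_\Omega g_{\Psi_L}\,dx\lesssim1 .
\]
\end{lemma}
\begin{proof}
Put $N_k=\int R^kd\cN$ and $J=\iiint(|\xi|-L)_+^k|\xi_*|FF_*\,dvdv_*dx$. We use \eqref{dual} with $\psi=(|\xi|-L)_+^k\le\jp v^2$ and $\Psi=(R-L)_+^k$. By \eqref{Rfacts},
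\[
(R-L)_+^k\lesssim(\min\{|\xi|,|\xi_*|\}-L)_+^k+|u|^k\le L^{-1}(|\xi|-L)_+^k|\xi_*|+|u|R^{k-1}.
\]
Hence $J\lesssim1+J/L+N_k^{1-1/k}$, with a constant independent of $L$. We fix $L$ so large that
\[
J\lesssim1+N_k^{1-1/k}.
\]
By \eqref{green} and \eqref{b1}, $\int\Delta|\xi|^k\,d\cN\le CZ$. So \eqref{p1} gives
\[
N_k\lesssim1+\int R^k\one_{\min\{|\xi|,|\xi_*|\}\ge cR}\,d\cN .
\]
The part of the last integral where $cR\le2L$ is bounded. On the rest, $|u|R^k\le R^{k+1}\lesssim(|\xi|-L)_+^k|\xi_*|$. Thus $N_k\lesssim1+J$, and therefore $N_k+J\lesssim1$. Since $|\xi'|\le R$, the bound for $\beta$ follows.

Finally, let $R\ge4L$. If $|u|\ge R/4$, then $R^{k+1}\le4|u|R^k$. Otherwise $\min\{|\xi|,|\xi_*|\}\ge R/2$ by \eqref{Rfacts}, and $R^{k+1}\lesssim(|\xi|-L)_+^k|\xi_*|$. So $\int g_{\Psi_L}dx\lesssim N_k+J$.
\end{proof}

\begin{lemma}\label{noconc}
For every $\delta>0$ there is $r_\delta>0$, depending only on $\delta$, $\Omega$, $A$ and $Z_+$, such that $\cN(B_{r_\delta}(x_0))\le\delta$ for all $x_0\in\R^2$.
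\end{lemma}
\begin{proof}
Write $B_r=B_r(x_0)$ and
\[
\alpha(r)=\frac1r\int_{\Omega\cap B_r}j\,dx,\qquad P(r)=\frac1r\int_{\Omega\cap B_r}\tr T\,dx .
\]
A half-line spends time at most $2r/|\xi|$ in $B_r$. So \eqref{birth} and Lemma \ref{weighted} give
\begin{equation}\label{k+1}
\frac1r\int_{\Omega\cap B_r}\int|\xi|^{k+1}F\,dvdx\lesssim1\qquad\text{for all }r>0 .
\end{equation}
By H\"older's inequality, $P(r)\lesssim\alpha(r)^{1-1/k}$. On the other hand, $\int_0^\infty\alpha(r)\,dr/r=Ij(x_0)\lesssim1$ by Lemma \ref{riesz}. Given $r_0\in(0,1/2)$, there is therefore $r\in[r_0,1]$ with $P(r)\lesssim|\log r_0|^{1/k-1}$.

Use \eqref{mom} with $X=\phi\tilde n$, where $0\le\phi\le1$ equals $1$ on $B_{r/2}$, vanishes outside $B_r$, and has $|\nabla\phi|\lesssim1/r$. This gives
\[
\int_{\p\Omega\cap B_{r/2}}z_F\,dS\lesssim P(r).
\]
Next, \eqref{b3} with a cutoff between $B_{r/4}$ and $B_{r/2}$ gives $\int_{\Omega\cap B_{r/4}}\det T\,dx\lesssim P(r)^2+P(r)$. By \eqref{c2},
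\[
\cN(B_{r_0/4})\lesssim K|\log r_0|^{1/k-1}+\frac1{\log K}.
\]
We choose first $K$ large and then $r_0$ small.
\end{proof}

\begin{lemma}\label{density}
We have $\|\rho\|_\infty+\|z_F\|_\infty\lesssim1$.
\end{lemma}
\begin{proof}
Let $\bar\rho=1+\|\rho\|_\infty$. The function $g_{|u|}$ is the spatial density of $\cN$. By \eqref{H1}, $\chi\Sigma\lesssim(\chi|u|\Sigma)^{3/4}$. Hence, by H\"older's inequality,
\[
g_1\lesssim\bar\rho^2,\qquad g_1\lesssim\bar\rho^{1/2}g_{|u|}^{3/4}.
\]
For $1\le a<2$, put $I_a(x)=\int_\Omega g_1(y)|x-y|^{-a}dy$. We use the first bound where $|x-y|\le\ell$. We use the second, with H\"older's inequality, where $\ell<|x-y|<r_\delta$ and where $|x-y|\ge r_\delta$. Lemma \ref{noconc} gives
\[
I_a(x)\lesssim\bar\rho^2\ell^{2-a}+\bar\rho^{1/2}\delta^{3/4}\ell^{1/2-a}+C_\delta\bar\rho^{1/2}.
\]
With $\ell=\delta^{1/2}/\bar\rho$, this becomes
\begin{equation}\label{Ia}
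I_a(x)^{1/a}\lesssim\delta^{1/a-1/2}\bar\rho+C_\delta\bar\rho^{1/2}\qquad\text{for all }x\in\overline\Omega .
\end{equation}
Now take $a=(k+1)/k$. Since $k>1$, we have $a<2$. H\"older's inequality in $(v,v_*)$ gives $g_R\le4Lg_1+g_1^{1/a}g_{\Psi_L}^{1/(k+1)}$. H\"older's inequality in $y$ and Lemma \ref{weighted} then give $Ig_R\lesssim I_1+I_a^{1/a}$. By Lemma \ref{pot} and \eqref{Ia},
\[
\bar\rho+\|z_F\|_\infty\lesssim1+\big(\delta^{1/2}+\delta^{1/a-1/2}\big)\bar\rho+C_\delta\bar\rho^{1/2}.
\]
A small choice of $\delta$ completes the proof.
\end{proof}

The axial velocity $\zeta$ does not transport particles, so it needs a separate argument.

\begin{lemma}\label{moments}
We have $\iint|\xi|^{-1/4}F\,dvdx\lesssim1$, and $\|m_q\|_\infty\lesssim1$ for every $q\ge0$.
\end{lemma}
\begin{proof}
By \eqref{birth}, \eqref{s3} and Lemma \ref{density},
\[
\iint|\xi|^{-1/4}F\,dvdx\lesssim\int|\xi|^{-5/4}d\beta\lesssim Z+\iiint\Sigma|u|^{-1/4}FF_*\,dvdv_*dx\lesssim1 .
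\]
Let $\psi=(x\cdot\xi)\jp\zeta^{k-1}$ and $\bar\zeta=(\zeta+\zeta_*)/2$. By conservation of momentum, replacing $\jp\zeta^{k-1}$ by $\jp\zeta^{k-1}-\jp{\bar\zeta}^{k-1}$ does not change $\Delta\psi$. This difference has modulus at most $|u|^{k-1}$ at each of the four velocities, so $|\Delta\psi|\lesssim R^k$. By \eqref{green}, \eqref{b1} and Lemma \ref{weighted}, $\iint|\xi|^2\jp\zeta^{k-1}F\lesssim1$. Together with \eqref{k+1} for a ball containing $\Omega$, this gives $\iint|\xi|^2\jp v^{k-1}F\lesssim1$. Therefore
\begin{equation}\label{tight}
\iint\jp v^{(k-1)/9}F\le\Big(\iint|\xi|^2\jp v^{k-1}F\Big)^{1/9}\Big(\iint|\xi|^{-1/4}F\Big)^{8/9}\lesssim1 .
\end{equation}

Fix $q\ge4$ and put $Y=\int_\Omega g_{E^{q+1}}\,dx$. We apply \eqref{pot1} with $\psi=\jp v^{q+1}$ and $\Psi=\jp E^{q+1}$. By Lemma \ref{density}, $g_\Psi\lesssim\|m_{q+1}\|_\infty$ and $\int g_\Psi\,dx\lesssim1+Y$. Splitting $Ig_\Psi$ at distance $\ell$ gives $\|m_{q+1}\|_\infty\lesssim1+\ell\|m_{q+1}\|_\infty+(1+Y)/\ell$. For small fixed $\ell$, we get
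\begin{equation}\label{mY}
\|m_{q+1}\|_\infty\lesssim1+Y .
\end{equation}
In \eqref{green} with $\psi=|v|^q$, the outgoing term is nonnegative, so $\int\Delta|v|^q\,d\cN\ge-CZ$. We combine this with \eqref{p2}. We always have $|u|\le2E$, and $|u|\ge E/2$ when $\min\{|v|,|v_*|\}<cE$. Hence
\[
Y\lesssim1+\iiint E^{q+1}\one_{\min\{|v|,|v_*|\}\ge cE}\,FF_*\,dvdv_*dx .
\]
Split the last integral at $E=E_0\geq1$. By \eqref{tight} and \eqref{mY},
\[
Y\lesssim E_0^{q+1}+\|m_{q+1}\|_\infty\iint_{|v_*|\ge cE_0}F_*\,dv_*dx\lesssim E_0^{q+1}+E_0^{-(k-1)/9}(1+Y).
\]
Taking $E_0$ large gives $Y\lesssim1$, and \eqref{mY} concludes the proof.
\end{proof}

\subsection{$L^\infty$ estimate}
We keep the whole loss term as a damping, bound it from below, and estimate the gain term pointwise by a velocity integral. This technique is used for large-amplitude initial data in \cite{DW,KS}. For Section \ref{sec:approx}, we allow the source to be smaller than the gain term.

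\begin{lemma}\label{linf}
Let $F=\cS(G,\nu^\chi[F],z)$, where $0\le G\le Q^\chi_+(F,F)$ and $e^{\varepsilon|v|^2}G\in L^\infty$. Suppose that
\[
z\ge z_F,\qquad \|z\|_{L^1}\ge\Lambda^{-1},\qquad \|z\|_\infty+\|m_A\|_\infty\le\Lambda .
\]
Then $z\gtrsim1$ and, for every $q\ge0$,
\[
\jp v^qQ^\chi_+(F,F)\lesssim\lambda e^{-\varepsilon|v|^2}\|m_{4q+4}\|_\infty^{1/2},\qquad \jp v^{q-A}F\lesssim1+\|m_{4q+4}\|_\infty^{1/2}.
\]
The last bound also holds on $\gamma_+$. The constants depend only on $\Omega$, $A$, $\Lambda$ and $q$.
\end{lemma}
\begin{proof}
Let $V=\{v:1\le|\xi|\le2,\ A\le|\zeta|\le A+1\}$. Since $\nu^\chi[F]\lesssim\jp v$, formula \eqref{duh} gives $F\gtrsim z(x_b)$ for $v\in V$, both in $\Omega$ and on $\gamma_+$. As $z\ge z_F$, Lemma \ref{visible} applies and gives $z\gtrsim1$. Thus $F\gtrsim1$ on $\Omega\times V$. For any $v$, the points $v_*\in V$ with $\zeta\zeta_*\le0$ satisfy $A\le|u|\lesssim\jp v$. By \eqref{H1},
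\begin{equation}\label{nulow}
\nu^\chi[F]\gtrsim\lambda e^{-\varepsilon|v|^2}\jp v^{-A}.
\end{equation}
Put $h=\|\jp v^{-A}F\|_\infty$. It is finite by \eqref{duh}, \eqref{nulow} and the assumption on $G$. We have $\int F^2dv\le\Lambda h$, and H\"older's inequality gives $\|\jp\cdot^{q+1}F\|_{L^{8/5}}^2\le m_{4q+4}^{1/2}(\int F^2dv)^{3/4}$. So \eqref{gain1} yields
\[
\jp v^qQ^\chi_+(F,F)\lesssim\lambda e^{-\varepsilon|v|^2}\|m_{4q+4}\|_\infty^{1/2}h^{3/4}.
\]
Inserting this and \eqref{nulow} in \eqref{duh}, we get $\jp v^{q-A}F\lesssim1+\|m_{4q+4}\|_\infty^{1/2}h^{3/4}$. For $q=0$, since $m_4\le m_A$, this reads $h\lesssim1+h^{3/4}$. Hence $h\lesssim1$, and both estimates follow.
\end{proof}

\subsection{Mass and energy estimates}

\begin{lemma}\label{massflux}
Every $\chi$-solution satisfies $\cE(F)\gtrsim Z$. If $Z\le1$, then $\cM(F)+\cE(F)\lesssim Z^{1/18}$. If \eqref{H2} holds, there is $Z_0=Z_0(\Omega,A)$ such that $\cM(F)\gtrsim Z^{1/50}$ whenever $Z\ge Z_0$.
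\end{lemma}
\begin{proof}
The first bound is contained in \eqref{b1}. If $Z\le1$, then \eqref{b1} and Lemma \ref{moments} give
\[
\cM\le\Big(\iint|\xi|^2F\Big)^{1/9}\Big(\iint|\xi|^{-1/4}F\Big)^{8/9}\lesssim Z^{1/9},\qquad \cE\le\Big(\cM\int_\Omega m_4\,dx\Big)^{1/2}\lesssim Z^{1/18}.
\]

Now assume \eqref{H2} and $Z\ge1$. We use only estimates whose constants are independent of $Z$. Put $w=Z^{0.49}$ and $u_0=Z^{0.24}$. Let $\theta$ be smooth with $0\le\theta\le1$, $\theta=0$ on $[0,1]$ and $\theta=1$ on $[2,\infty)$. Set
\[
\psi_1=|\xi|\,\theta(|\xi|/w),\qquad \psi_2=(x\cdot\xi)\,\theta(|\xi|/w).
\]
Their first derivatives in $v$ are bounded, their second derivatives are $O(1/w)$, and they vanish for $|\xi|\le w$. Expanding around $(v+v_*)/2$, and using \eqref{Rfacts} and \eqref{b1}, we get
\begin{equation}\label{psi}
|\Delta\psi_i|\lesssim\min\{|u|,|u|^2/w\}\one_{R\ge w},\qquad \int_{\gamma_+\cup\gamma_-}|\psi_i|F\,d\gamma\lesssim Z/w .
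\end{equation}
We divide the collisions into three classes.

\textbf{Case 1.} ($|u|\le u_0$) Apply \eqref{c1} with $K=2$ and $W=w^{-1}|u|^2\one_{|u|\le u_0,\,R\ge w}$. Since $|u|\Sigma$ is bounded, the contribution of this class to $\int|\Delta\psi_i|\,d\cN$ is
\[
\lesssim Z^2w^{-3}+Zu_0^2w^{-1}\lesssim Z^{0.99}.
\]

\textbf{Case 2.} ($|u|>u_0$ and $\max\{|\xi|,|\xi_*|\}\ge1$) By \eqref{H2} and \eqref{c2}, $\int g_1\,dx\le A\,\cN(\Omega)\lesssim Z^2$. Hence \eqref{dual} gives $\int\rho j\,dx\lesssim Z^4$. Since $|u|^2\Sigma\lesssim u_0^{-13}$ in this class, its contribution is
\[
\lesssim u_0^{-13}\int_\Omega\rho j\,dx\lesssim Z^{0.88}.
\]

\textbf{Case 3.} ($|u|>u_0$ and $|\xi|,|\xi_*|<1$) Here $\psi_i(v)=\psi_i(v_*)=0$. Since $|\psi_2|\lesssim\psi_1$, we have $|\Delta\psi_2|\lesssim\Delta\psi_1$. By \eqref{green} and \eqref{psi}, the integral of $\Delta\psi_1$ over all collisions is at most $CZ/w$. By Cases 1 and 2, its integral over this class is $O(Z^{0.99})$.

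Altogether, $\int|\Delta\psi_2|\,d\cN\lesssim Z^{0.99}$. Formula \eqref{green} with $\psi=\psi_2$ then gives $\iint|\xi|^2\theta(|\xi|/w)F\lesssim Z^{0.99}$. By \eqref{b1},
\[
Z\lesssim\iint|\xi|^2F\,dvdx\lesssim Z^{0.99}+w^2\cM(F).
\]
For large $Z$ we conclude that $\cM(F)\gtrsim Z/w^2=Z^{1/50}$.
\end{proof}

\section{Existence for the modified kernel}\label{sec:approx}

Let $\Gamma(v)\ge0$ be such that $\jp v^q\Gamma$ is bounded for every $q$, and let $\Lambda_1,\Lambda_2>0$. The set
\[
\cK=\{(G,\nu,z):\ 0\le G\le\Gamma(v),\ 0\le\nu\le\Lambda_2\jp v,\ 0\le z\le\Lambda_1\}
\]
is closed and convex in $L^1(dvdx)\times L^1(\jp v^{-5}dvdx)\times L^1(\p\Omega)$. For elements of $\cK$,
\begin{equation}\label{dom}
0\le\cS(G,\nu,z)\le\overline F(v):=C\big(\Lambda_1e^{-|v|^2/A}+\Gamma(v)/|\xi|\big),
\end{equation}
and $\jp v^q\overline F\in L^1\cap L^{8/5}$ for every $q$.

\begin{lemma}\label{compact}
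Let $(G_i,\nu_i,z_i)\in\cK$ and $F_i=\cS(G_i,\nu_i,z_i)$. Let $\chi_i$ have parameters $(\lambda_i,\varepsilon_i)$, and put $\Phi_i=(Q^{\chi_i}_+(F_i,F_i),\nu^{\chi_i}[F_i])$. In the norms above, the following hold.
\begin{enumerate}
\item If $(G_i,\nu_i,z_i)\to(G,\nu,z)$ and $F=\cS(G,\nu,z)$, then $\jp v^qF_i\to\jp v^qF$ in $L^1$ for every $q$, and $z_{F_i}\to z_F$. If also $\chi_i\to\chi$, then $\Phi_i\to(Q^\chi_+(F,F),\nu^\chi[F])$.
\item The sequence $\Phi_i$ is always relatively compact.
\item If $(G_i,\nu_i)$ converges, then $z_{F_i}$ is relatively compact.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{dom} and \eqref{gain1}, the two components of $\Phi_i$ are bounded by $C_q\jp v^{-q}$ and $C\jp v$. So a.e.\ convergence of $\Phi_i$ implies convergence in norm. Also $|\chi_i-\chi|\le(|\lambda_i-\lambda|+|\varepsilon_i-\varepsilon|)\jp E^2$, so $\Phi_i$ is uniformly Lipschitz in $(\lambda_i,\varepsilon_i)\in[0,1]^2$. We may therefore take $\chi_i=\chi$.

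(1) Any subsequence has a further subsequence along which $z_i$ converges a.e., and $G_i,\nu_i$ converge in $L^1$ on a.e.\ characteristic. Then $F_i\to F$ a.e.\ in $\Omega\times\R^3$ and on $\gamma_+$. The claims follow from \eqref{dom}, dominated convergence and \eqref{gain1}.

(2) Let $F_i^\delta=F_i\one_{|\xi|\ge\delta,\,|v|\le1/\delta}$. By \eqref{dom} and \eqref{gain1}, replacing $F_i$ by $F_i^\delta$ changes $\Phi_i$ by an amount that tends to zero with $\delta$, uniformly in $i$. So we fix $\delta$. Both $F_i^\delta$ and $\xi\cdot\nabla_xF_i^\delta$ are uniformly bounded and compactly supported in $v$. By the averaging lemma \cite{GLPS}, $\int\phi F_i^\delta\,dv$ is bounded in $H^{1/2}_{\rm loc}(\Omega)$ for each $\phi\in C_c(\R^3)$. A diagonal argument over a countable dense set of $\phi$ gives a subsequence along which $F_i^\delta(x,\cdot)$ converges weakly in $L^2(\R^3)$ for a.e.\ $x$. Then $\nu^\chi[F_i^\delta]$ converges a.e., and so does $Q^\chi_+(F_i^\delta,F_i^\delta)$ by Lemma \ref{gain}.

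(3) Write $z_{F_i}=z_{\cS(G_i,\nu_i,0)}+K_{\nu_i}z_i$, where $K_\nu z:=z_{\cS(0,\nu,z)}$. The first term converges by (1). Let $\nu=\lim\nu_i$. Since $z_i\le\Lambda_1$, dominated convergence gives
\[
\|K_{\nu_i}z_i-K_\nu z_i\|_{L^1}\le A\Lambda_1\int_{\gamma_+}e^{-|v|^2/A}\Big|e^{-\int_0^{t_b}\nu_i}-e^{-\int_0^{t_b}\nu}\Big|\,d\gamma\to0 .
\]
By \eqref{angle} and \eqref{wall}, $K_\nu$ is an integral operator with a bounded kernel on $\p\Omega\times\p\Omega$. It is therefore compact on $L^2(\p\Omega)$.
\end{proof}

Let $\cF$ and $m$ be as in Theorem \ref{main}. By Lemma \ref{massflux}, there are $0<Z_-<Z_+$ such that every $\chi$-solution satisfies
\begin{equation}\label{ends}
\cF(F)<m\ \text{ if }Z(F)\le Z_-,\qquad \cF(F)>m\ \text{ if }Z(F)\ge Z_+ .
\end{equation}

\begin{lemma}\label{approx}
Let $0<\varepsilon\le1$ and $\chi=e^{-\varepsilon E^2}$. Then there is a $\chi$-solution with $\cF(F)=m$.
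\end{lemma}
\begin{proof}
By Lemma \ref{moments}, there is $\Lambda_0>0$ such that $\|m_A\|_{L^6}^2\le\Lambda_0$ for every bounded solution with a modified kernel and $Z\le Z_+$. Let $\Gamma=\Lambda_*e^{-\varepsilon|v|^2}$, where $\Lambda_*$ will be chosen below. Let $\cK_0$ be the closed convex subset of $\cK$ where $Z_-\le\|z\|_{L^1}\le Z_+$.

Given $(G,\nu,z)\in\cK_0$, put $F=\cS(G,\nu,z)$ and define
\begin{gather*}
\lambda=\frac{\Lambda_0}{\max\{\Lambda_0,\|m_A\|_{L^6}^2\}},\qquad \chi_F=\lambda e^{-\varepsilon E^2},\\
\tilde G=\min\{Q^{\chi_F}_+(F,F),\Gamma\},\qquad \tilde\nu=\nu^{\chi_F}[F],\qquad \hat z=z_{\cS(\tilde G,\tilde\nu,z)} .
\end{gather*}
Let $\tilde Z$ be the point of $[Z_-,Z_+]$ nearest to $\|z\|_{L^1}+m-\cF(F)$. Finally, set
\[
\tilde z=\tau\hat z+\frac{\tilde Z-\tau\|\hat z\|_{L^1}}{|\p\Omega|},\qquad \tau=\frac{\tilde Z}{\max\{\tilde Z,\|\hat z\|_{L^1}\}},
\]
so that $\tilde z\ge0$ and $\|\tilde z\|_{L^1}=\tilde Z$.

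By \eqref{duh} and \eqref{wall}, $\tilde z\lesssim Z_++\|\Gamma\|_{L^1}$. We choose $\Lambda_1$ larger than this bound and than $Z_+/|\p\Omega|$. By \eqref{dom}, we can then choose $\Lambda_2$ so that $\tilde\nu\le\Lambda_2\jp v$. Thus $(G,\nu,z)\mapsto(\tilde G,\tilde\nu,\tilde z)$ maps the nonempty set $\cK_0$ into itself. It is continuous by Lemma \ref{compact}(1), since $m_A$ is uniformly bounded on $\cK_0$. Its image is relatively compact by parts (2) and (3). Schauder's theorem gives a fixed point.

At the fixed point, $\hat z=z_F$ and $\tilde Z=\|z\|_{L^1}$. Integrating the equation for $F$, we find
\begin{equation}\label{loss}
\|z_F\|_{L^1}-\|z\|_{L^1}=\iint\big(G-Q^{\chi_F}_+(F,F)\big)\,dvdx\le0 .
\end{equation}
Hence $\tau=1$ and $z=z_F+d$ for a constant $0\le d\le Z_+/|\p\Omega|$. Take $\Psi=\jp v^A\jp{v_*}^A$, so that $\jp{v'}^A\le\Psi$ and $R\lesssim\Psi$. By the choice of $\lambda$,
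\[
\|g_\Psi\|_{L^3}\lesssim\lambda\|m_A\|_{L^6}^2\le\Lambda_0 .
\]
By H\"older's inequality, $Ig_\Psi\lesssim\Lambda_0$ on $\overline\Omega$. Lemma \ref{pot} now gives $\|z\|_\infty+\|m_A\|_\infty\lesssim Z_++\Lambda_0$. Lemma \ref{linf} with $q=0$ yields $Q^{\chi_F}_+(F,F)\le C_*e^{-\varepsilon|v|^2}$, where $C_*$ depends only on $\Omega$, $A$, $Z_\pm$ and $\Lambda_0$. In particular $C_*$ does not depend on $\Lambda_*$, and we take $\Lambda_*=C_*$.

With this choice, $G=Q^{\chi_F}_+(F,F)$, and \eqref{loss} gives $d=0$. All moments of $F$ are bounded by \eqref{dom}, so Lemma \ref{linf} shows that $F$ is a $\chi_F$-solution. Since $Z(F)\le Z_+$, the definition of $\Lambda_0$ gives $\lambda=1$.

It remains to check the normalization. If $\cF(F)<m$, the identity $\tilde Z=Z(F)$ forces $Z(F)=Z_+$. If $\cF(F)>m$, it forces $Z(F)=Z_-$. Both contradict \eqref{ends}. Therefore $\cF(F)=m$.
\end{proof}

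\section{Existence for the original kernel}

\noindent\textbf{Proof of Theorem \ref{main}.}
Let $F$ be any $\chi$-solution with $\cF(F)=m$. By \eqref{ends}, $Z_-\le Z(F)\le Z_+$. Lemmas \ref{density} and \ref{moments} bound $z_F$ and all the moments $m_q$. By \eqref{gain1}, $e^{\varepsilon|v|^2}Q^\chi_+(F,F)$ is bounded, so Lemma \ref{linf} applies with $G=Q^\chi_+(F,F)$ and $z=z_F$. We obtain
\begin{equation}\label{final}
C^{-1}\le z_F\le C,\qquad \nu^\chi[F]\le C\jp v,\qquad F+Q^\chi_+(F,F)\le C_q\jp v^{-q},
\end{equation}
with constants depending only on $\Omega$, $A$, $m$ and $q$. The bound for $F$ also holds on $\gamma_+$. The first term in \eqref{duh} shows that $F>0$ a.e. For $\chi=1$, this proves the second part of the theorem.

For existence, let $\varepsilon_i\to0$ and $\chi_i=e^{-\varepsilon_iE^2}$, and let $F_i$ be given by Lemma \ref{approx}. By \eqref{final}, the triples
\[
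(G_i,\nu_i,z_i)=\big(Q^{\chi_i}_+(F_i,F_i),\ \nu^{\chi_i}[F_i],\ z_{F_i}\big)
\]
lie in one set $\cK$, with $\Gamma(v)=\inf_{q\in\mathbb N}C_q\jp v^{-q}$, and $F_i=\cS(G_i,\nu_i,z_i)$. By Lemma \ref{compact}(2) and (3), a subsequence converges to some $(G,\nu,z)\in\cK$. Put $F=\cS(G,\nu,z)$. Lemma \ref{compact}(1) gives
\[
G=Q_+(F,F),\qquad \nu=\nu[F],\qquad z=z_F,\qquad \cF(F)=m .
\]
Along a further subsequence, $F_i\to F$ a.e.\ in $\Omega\times\R^3$ and on $\gamma_+$, so the bounds \eqref{final} pass to the limit. Thus $F$ is a bounded solution of \eqref{BE}, \eqref{BC}. \qed

\end{document}
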